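\documentclass[11pt]{article}
\usepackage{amssymb,amsfonts,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{{\bf R}}
\newcommand{\Sp}{{\bf S}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\done}{\hfill$\Box$\medskip}

\title{Payne's nodal conjecture holds for convex domains\\ in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the nodal set of every second Dirichlet eigenfunction of a bounded convex domain $\Omega\subset\R^N$ meets $\partial\Omega$. For $N=2$ this is the theorem of Melas and Alessandrini; for $N\ge3$ it answers a question of Yau. No smoothness, symmetry or thinness is assumed, and the result also holds on the sphere. We conjugate the Laplacian by its ground state and obtain a degenerate operator which carries no boundary condition, so that derivatives of its eigenfunctions are admissible test functions. These derivatives have negative total energy, yet they are orthogonal, for the energy form, to the restriction of the eigenfunction to any interior nodal domain. The method also shows that a $k$-th eigenfunction, $k\ge2$, has at most $k-2$ interior nodal domains, and it gives explicit boundary estimates.
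\end{abstract}

\section{Introduction and main results}

By Courant's theorem, a second Dirichlet eigenfunction $u$ of a bounded domain $\Omega$ has exactly two nodal domains. A basic question is whether one of them can surround the other. In 1967 Payne \cite{P1} conjectured that in the plane this does not happen, that is, that the nodal set
$$\cN(u):=\overline{\{x\in\Omega:\ u(x)=0\}}$$
always meets $\partial\Omega$.

For planar convex domains the conjecture was proved under symmetry assumptions by Payne \cite{P2} and Lin \cite{Li}, and for long thin domains by Jerison \cite{J1}. Melas \cite{Me} then proved it for all smooth convex planar domains, and Alessandrini \cite{Al} removed the smoothness assumption. Both proofs depend on the topology of curves in the plane. Yau \cite[Problem 45]{Y} asked whether Melas' theorem extends to higher dimensions, and to what extent it holds on manifolds.

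Some assumption on the domain is necessary. A multiply connected planar counterexample was found by M. Hoffmann-Ostenhof, T. Hoffmann-Ostenhof and Nadirashvili \cite{HHN}; see \cite{DGH}, \cite{FL} for examples with few holes. Fournais \cite{Fo} gave counterexamples in every dimension, and Kennedy \cite{Ke} gave simply connected ones for $N\ge3$.

The positive results that we know for $N\ge3$ concern special shapes. The closest to the present work are those of Jerison \cite{J2} on long thin convex domains and of Damascelli \cite{Da} on domains which are convex and symmetric in orthogonal directions; see also Freitas and Krej\v{c}i\v{r}\'{\i}k \cite{FK} on thin tubes. As far as we know, the case of a general convex domain has remained open in each dimension $N\ge3$. The purpose of this work is to settle it.

In what follows $N\ge2$. A {\em convex domain} in $\R^N$ is a nonempty bounded open convex set. A convex domain in the unit sphere $\Sp^N$ is the intersection of $\Sp^N$ with a nonempty open convex cone different from $\R^{N+1}$; it lies in an open hemisphere. In both cases $\Omega$ is a Lipschitz domain, and $\partial\Omega$ is a Lipschitz graph over $\Sp^{N-1}$ in polar coordinates about an interior point. We denote by $\lambda_1<\lambda_2\le\lambda_3\le\cdots$ the Dirichlet eigenvalues of $-\Delta$ in $\Omega$, and by $\varphi_1>0,\varphi_2,\varphi_3,\dots$ an orthonormal basis of corresponding real eigenfunctions.

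Our main result is the following.

\begin{theorem}\label{payne}
Let $\Omega$ be a convex domain in $\R^N$ or in $\Sp^N$, $N\ge2$, and let $u$ be any eigenfunction with eigenvalue $\lambda_2$. Then
$$\cN(u)\cap\partial\Omega\neq\emptyset .$$
Moreover, this set disconnects $\partial\Omega$ and has positive $(N-2)$-dimensional Hausdorff measure.
\end{theorem}

It is deduced from a statement on the boundary values of the quotient $u/\varphi_1$.

\begin{theorem}\label{sign}
{\bf (Change of sign on the boundary)} Let $\Omega$ and $u$ be as in Theorem \ref{payne}. Then $w:=u/\varphi_1$ extends to a Lipschitz function on $\overline\Omega$, and
$$\min_{\partial\Omega}w<0<\max_{\partial\Omega}w .$$
\end{theorem}

When $\partial\Omega$ is smooth, this says that the normal derivative of $u$ takes both signs.

For higher eigenfunctions we obtain a counterpart of Courant's theorem. Let us call a nodal domain {\em interior} if its closure is contained in $\Omega$.

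\begin{theorem}\label{higher}
Let $\Omega$ be a convex domain in $\R^N$ or in $\Sp^N$, $N\ge2$, and let $u$ be an eigenfunction with eigenvalue $\lambda_k$, $k\ge2$. Then $u$ has at most $k-2$ interior nodal domains. In particular, if $u$ has $k$ nodal domains, then $\cN(u)$ meets $\partial\Omega$.
\end{theorem}

In Euclidean space Theorem \ref{sign} can be made quantitative. We write $f_+=\max\{f,0\}$.

\begin{theorem}\label{quant}
Let $\Omega\subset\R^N$ be a convex domain of diameter $D$, let $u$ be an eigenfunction with eigenvalue $\lambda_2$ and $\int_\Omega u^2dx=1$, and let $w=u/\varphi_1$. Then
\begin{equation}\label{q1}
\max_{\partial\Omega}w\ \ge\ \frac{\pi^2}{2\pi^2+(\lambda_2-\lambda_1)D^2}\int_\Omega|u|\,\varphi_1\,dx
\end{equation}
and
\begin{equation}\label{q2}
\max_{\partial\Omega}w\ \ge\ \Big(\int_\Omega u_+^2\,dx\Big)^{\frac12}-(2N+4)^{\frac13}\Big(\frac{\lambda_2}{\lambda_1}-1\Big)^{\frac23}.
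\end{equation}
\end{theorem}

Replacing $u$ by $-u$ gives bounds for the minimum. Since $\lambda_2/\lambda_1\le1+4/N$ (see \cite{PPW}, \cite{Th}), the last term in (\ref{q2}) is $O(N^{-1/3})$, uniformly in the domain.

Our starting point is the approach of Filippas, Moschini and Tertikas \cite{FMT} to heat kernels of critical Schr\"odinger operators, which builds on Davies and Simon \cite{DS}. They replace a Dirichlet operator by the degenerate operator
$$L:=\frac{1}{\varphi_1^2}\,{\rm div}\,(\varphi_1^2\,\nabla\ ),$$
and exploit the fact that the degeneracy of the weight removes the boundary condition: the weighted spaces $H^1$ and $H^1_0$ coincide \cite[Theorem 2.11]{FMT}. In that paper this allows cut off functions that do not vanish on $\partial\Omega$ in Moser's iteration. Here it allows us to use the partial derivatives of $w$ as test functions, whereas those of $u$ violate the Dirichlet condition.

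Let us describe the argument in $\R^N$. The form
$$Q[f]=\int_\Omega\big(|\nabla f|^2-(\lambda_2-\lambda_1)f^2\big)\varphi_1^2\,dx$$
is nonnegative on functions of weighted mean zero. The log-concavity of $\varphi_1$ implies that $Q[\partial_iw]<0$ for some $i$. If $\{u>0\}$ were an interior nodal domain, the translation invariance of the Laplacian would give $Q[\partial_iw-cw_+]=Q[\partial_iw]$ for every constant $c$. A suitable $c$ makes the mean zero, and this is a contradiction.

Several ingredients come from elsewhere. The quotient $w$ and the log-concavity theorem of Brascamp and Lieb \cite{BL} were used together by Singer, Wong, Yau and Yau \cite{SWYY} to estimate $\lambda_2-\lambda_1$. Testing a Poincar\'e inequality with the derivatives of its own extremal, and comparing with Bochner's formula, is an argument of Klartag \cite{Kl} and of Barthe and Klartag \cite{BK}, who used it to study symmetry and multiplicity for log-concave measures. Translation invariance enters through an identity of Rellich type \cite{Re}. The new step is to see that, by this identity, an interior nodal domain corrects the mean of $\partial_iw$ at no cost in energy.

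Section 2 contains the properties of $L$ up to the boundary. Theorems \ref{payne}, \ref{sign} and \ref{higher} are proved in Section 3, and Theorem \ref{quant} in Section 4.

\section{Estimates up to the boundary for the degenerate operator}

This section shows that the first derivatives of $u/\varphi_1$ belong to the form domain of $L$ (Theorems \ref{density} and \ref{hessian}) and that they are bounded (Theorem \ref{lip}).

From now on $\Omega$ is a convex domain in $\R^N$ or $\Sp^N$, $dx$ is the Riemannian measure and $\nabla^2$ is the Riemannian Hessian. Integrals are over $\Omega$ unless otherwise indicated. We set
$$dm:=\varphi_1^2\,dx,\qquad A:=-2\,\nabla^2\log\varphi_1,\qquad
\kappa:=\begin{cases}0&\mbox{in }\R^N,\\ N-1&\mbox{in }\Sp^N.\end{cases}$$
Thus $m$ is a probability measure, and
\begin{equation}\label{conj}
Lf=\Delta f+2\,\nabla\log\varphi_1\cdot\nabla f=\varphi_1^{-1}(\Delta+\lambda_1)(\varphi_1f).
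\end{equation}
Bochner's formula for $L$ reads
\begin{equation}\label{bochner}
\tfrac12L|\nabla f|^2=|\nabla^2f|^2+\kappa|\nabla f|^2+A(\nabla f,\nabla f)+\nabla f\cdot\nabla Lf .
\end{equation}
Eigenfunctions are real analytic in $\Omega$. Since $\Omega$ is Lipschitz, they are continuous on $\overline\Omega$ and vanish on $\partial\Omega$. We shall use two known results.

\begin{proposition}\label{logc}
{\bf (Log-concavity)} (i) We have $A\ge0$ in $\Omega$.

(ii) If $\Omega\subset\R^N$ has diameter $D$, then $A\ge2\pi^2D^{-2}I$ in $\Omega$.
\end{proposition}

Part (i) is due to Brascamp and Lieb \cite{BL} in $\R^N$, and to Lee and Wang \cite{LW} in $\Sp^N$; see also \cite{SWW}. Part (ii), which is needed only for (\ref{q1}), follows on letting $y\to x$ in the estimate of Andrews and Clutterbuck \cite{AC},
$$\big(\nabla\log\varphi_1(y)-\nabla\log\varphi_1(x)\big)\cdot\frac{y-x}{|y-x|}\le-\frac{2\pi}{D}\tan\frac{\pi|y-x|}{2D}.$$
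It is enough to know these results for smooth domains with positive second fundamental form. Indeed, every convex domain is an increasing union of such domains (on the sphere, use the central projection of the hemisphere), and their normalized ground states converge to $\varphi_1$ in $C^2_{\rm loc}(\Omega)$.

\begin{proposition}\label{iu}
{\bf (Heat kernel bound)} There is $C=C(\Omega)$ such that the Dirichlet heat kernel of $\Omega$ satisfies $p(1,x,y)\le C\varphi_1(x)\varphi_1(y)$ for all $x,y\in\Omega$.
\end{proposition}

For bounded Lipschitz domains of $\R^N$ this is proved in \cite{DS}. For bounded inner uniform domains of a complete Riemannian manifold, a class that contains all our domains, it is contained in \cite[Theorem 1.1]{LSC}.

Consider the Hilbert space
$$\cH:=\Big\{f\in H^1_{\rm loc}(\Omega):\ \|f\|_{\cH}^2:=\int\big(|\nabla f|^2+f^2\big)\,dm<\infty\Big\},$$
whose definition involves no boundary condition. The next statement is the analogue of \cite[Theorem 2.11]{FMT} for the weight $\varphi_1^2$. We include its short proof because $\partial\Omega$ need not be smooth.

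\begin{theorem}\label{density}
{\bf (Density)} The space $C_0^\infty(\Omega)$ is dense in $\cH$, and nonnegative elements of $\cH$ have nonnegative approximations. The map $f\mapsto\varphi_1f$ is an isomorphism of $\cH$ onto $H^1_0(\Omega)$, and
\begin{equation}\label{gs}
\int|\nabla f|^2dm=\int\big(|\nabla(\varphi_1f)|^2-\lambda_1\varphi_1^2f^2\big)\,dx,\qquad f\in\cH .
\end{equation}
\end{theorem}

{\em Proof:} By truncation, bounded functions are dense in $\cH$. Let $f\in\cH$ be bounded and let $\chi_\epsilon:=\min\{1,(\varphi_1/\epsilon-1)_+\}$. Then $\chi_\epsilon$ has compact support in $\Omega$, it tends to $1$ pointwise as $\epsilon\to0$, and
$$\int|\nabla\chi_\epsilon|^2dm\le4\int_{\{\epsilon<\varphi_1<2\epsilon\}}|\nabla\varphi_1|^2dx\to0 .$$
Hence $\chi_\epsilon f\to f$ in $\cH$, and it remains to mollify $\chi_\epsilon f$. Each of these steps preserves nonnegativity.

For $f\in C_0^\infty(\Omega)$, (\ref{gs}) follows from (\ref{conj}) by integration by parts. Multiplication by $\varphi_1$ is therefore a bijection of $C_0^\infty(\Omega)$ under which the norms of $\cH$ and $H^1_0(\Omega)$ are equivalent. The remaining claims follow by density. \done

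Let now $u$ be an eigenfunction with eigenvalue $\lambda_k$, $k\ge2$. We define
$$w:=\frac{u}{\varphi_1},\qquad\mu:=\lambda_k-\lambda_1>0,\qquad Q[f,g]:=\int\big(\nabla f\cdot\nabla g-\mu fg\big)\,dm,$$
and we write $Q[f]:=Q[f,f]$. By (\ref{conj}) and Theorem \ref{density} we have $w\in\cH$ and
\begin{equation}\label{weq}
Lw=-\mu w,\qquad\int w\,dm=0,\qquad Q[w,f]=0\quad\mbox{for all }f\in\cH .
\end{equation}
In particular $\int|\nabla w|^2dm=\mu\int w^2dm$. Expanding $\varphi_1f$ in eigenfunctions, we also get
\begin{equation}\label{spec}
Q[f]=\sum_{j\ge1}(\lambda_j-\lambda_k)\Big(\int f\varphi_1\varphi_j\,dx\Big)^2,\qquad f\in\cH .
\end{equation}

\begin{theorem}\label{hessian}
{\bf (Weighted Hessian estimate)} We have
\begin{equation}\label{hess}
\int\Big(|\nabla^2w|^2+\kappa|\nabla w|^2+A(\nabla w,\nabla w)\Big)dm\le\mu\int|\nabla w|^2dm .
\end{equation}
\end{theorem}

{\em Proof:} For $0<\epsilon<\max\varphi_1$ let $\Omega_\epsilon:=\{\varphi_1>\epsilon\}$, a relatively compact subset of $\Omega$. By Proposition \ref{logc}(i), every critical point of $\varphi_1$ is a global maximum. Hence $\partial\Omega_\epsilon$ is smooth. Its second fundamental form $II$ is the restriction of $A/(2|\nabla\log\varphi_1|)$ to the tangent space, so $II\ge0$. On $\overline{\Omega_\epsilon}$ the operator $L$ has smooth coefficients, and the Neumann problem
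$$f_\epsilon-Lf_\epsilon=(1+\mu)w\quad\mbox{in }\Omega_\epsilon,\qquad\partial_\nu f_\epsilon=0\quad\mbox{on }\partial\Omega_\epsilon$$
has a unique solution $f_\epsilon\in C^\infty(\overline{\Omega_\epsilon})$. Differentiating the boundary condition along $\nabla f_\epsilon$, which is tangential, gives $\partial_\nu|\nabla f_\epsilon|^2=-2\,II(\nabla f_\epsilon,\nabla f_\epsilon)\le0$, where $\nu$ is the outer normal. Integration of (\ref{bochner}) thus yields
\begin{equation}\label{reilly}
\int_{\Omega_\epsilon}\Big(|\nabla^2f_\epsilon|^2+\kappa|\nabla f_\epsilon|^2+A(\nabla f_\epsilon,\nabla f_\epsilon)\Big)dm\le\int_{\Omega_\epsilon}(Lf_\epsilon)^2dm .
\end{equation}

We next show that $f_\epsilon\to w$. The weak form of the Neumann problem gives
\begin{equation}\label{weak}
\int_{\Omega_\epsilon}\big(\nabla f_\epsilon\cdot\nabla g+f_\epsilon g\big)\,dm=(1+\mu)\int_{\Omega_\epsilon}wg\,dm,\qquad g\in H^1(\Omega_\epsilon).
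\end{equation}
The choice $g=f_\epsilon$ shows that the pairs $(f_\epsilon,\nabla f_\epsilon)$, extended by zero, are bounded in $L^2(m)$. Along a sequence $\epsilon\to0$ they converge weakly. Since the sets $\Omega_\epsilon$ exhaust $\Omega$, the limit has the form $(f,\nabla f)$ with $f\in\cH$, and
$$\langle f,g\rangle_{\cH}=(1+\mu)\int wg\,dm,\qquad g\in\cH .$$
By (\ref{weq}) the function $w$ satisfies the same identity, so $f=w$. Taking $g=f_\epsilon$ in (\ref{weak}) once more, we find
$$\int_{\Omega_\epsilon}\big(|\nabla f_\epsilon|^2+f_\epsilon^2\big)\,dm\to(1+\mu)\int w^2dm=\|w\|_{\cH}^2,$$
so the convergence is strong. As $Lf_\epsilon=f_\epsilon-(1+\mu)w$, the right hand side of (\ref{reilly}) tends to $\mu^2\int w^2dm=\mu\int|\nabla w|^2dm$.

All three terms on the left of (\ref{reilly}) are nonnegative. Hence $f_\epsilon\to w$ weakly in $H^2(\Omega_\delta)$ for each fixed $\delta>0$. Lower semicontinuity gives (\ref{hess}) with the left integral restricted to $\Omega_\delta$, and we let $\delta\to0$. \done

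\begin{theorem}\label{lip}
{\bf (Lipschitz estimate up to the boundary)} The function $w$ extends to a Lipschitz function on $\overline\Omega$.
\end{theorem}

{\em Proof:} Let $g:=(1+|\nabla w|^2)^{1/2}$. Then $|\nabla g|\le|\nabla^2w|$, so $g\in\cH$ by Theorem \ref{hessian}. By (\ref{bochner}),
$$gLg=\tfrac12L|\nabla w|^2-|\nabla g|^2\ge-\mu|\nabla w|^2\ge-\mu g^2 .$$
Thus $Q[g,f]\le0$ for all nonnegative $f\in C_0^\infty(\Omega)$, and by Theorem \ref{density} for all nonnegative $f\in\cH$.

Let $P_tf:=e^{\lambda_1t}\varphi_1^{-1}e^{t\Delta}(\varphi_1f)$, where $e^{t\Delta}$ is the Dirichlet semigroup. This is the symmetric, positivity preserving semigroup on $L^2(m)$ associated with the form (\ref{gs}). For nonnegative $f\in C_0^\infty(\Omega)$ we have
$$\frac{d}{dt}\Big(e^{\mu t}\int g\,P_tf\,dm\Big)=-e^{\mu t}Q[g,P_tf]\ge0 .$$
It follows that $g\le e^{\mu}P_1g$. By Proposition \ref{iu}, $P_1g\le Ce^{\lambda_1}\int g\,dm$. So $\nabla w$ is bounded, and the claim follows from the convexity of $\Omega$. \done

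\section{Nodal sets and the boundary}

In Subsection 3.1 we evaluate the form $Q$ on derivatives and on truncations of $w$. Subsection 3.2 treats the second eigenfunction and Subsection 3.3 the higher ones.

\subsection{Derivatives and truncations as test functions}

Here $k\ge2$ is still arbitrary. Let $\cK$ be the following family of Killing fields:
$$\cK:=\{\partial_1,\dots,\partial_N\}\ \mbox{ in }\R^N,\qquad\cK:=\{x_i\partial_j-x_j\partial_i:\ 1\le i<j\le N+1\}\ \mbox{ in }\Sp^N .$$
For every smooth function $f$,
\begin{equation}\label{frame}
\sum_{K\in\cK}(Kf)^2=|\nabla f|^2,\qquad\sum_{K\in\cK}|\nabla(Kf)|^2=|\nabla^2f|^2+\kappa|\nabla f|^2 .
\end{equation}
In $\R^N$ this is clear. On the sphere, rotations act on the span of $\cK$ by matrices which are orthogonal in this basis, so it suffices to check (\ref{frame}) at the north pole. In the coordinates $x_1,\dots,x_N$ the metric is Euclidean up to $O(|x|^2)$. The fields with $j=N+1$ are $-(1-|x|^2)^{1/2}\partial_i$, and at $x=0$ they contribute $|\nabla f|^2$ and $|\nabla^2f|^2$ to the two sums. The other fields contribute $0$ and $\sum_{i<j\le N}\big((\partial_if)^2+(\partial_jf)^2\big)=(N-1)|\nabla f|^2$.

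\begin{lemma}\label{neg}
{\bf (Negative energy of the derivatives)} We have $Kw\in\cH$ for all $K\in\cK$, and
$$\sum_{K\in\cK}Q[Kw]\le-E<0,\qquad\mbox{where }\ E:=\int A(\nabla w,\nabla w)\,dm .$$
\end{lemma}

{\em Proof:} Everything except $E>0$ follows from (\ref{frame}) and (\ref{hess}). Let $\psi$ be a bounded smooth function with $\nabla^2\psi>0$ in $\Omega$. We may take $\psi=|x|^2$ in $\R^N$, and $\psi=-x_{N+1}$ if $\Omega$ lies in the hemisphere $\{x_{N+1}>0\}$. The function $-2\log\varphi_1-\psi$ tends to $+\infty$ at $\partial\Omega$, so it has an interior minimum, and there $A\ge\nabla^2\psi$. Hence $A$ is positive definite on some ball. If $E=0$, then $w$ is constant on this ball because $A\ge0$ everywhere, and so it is constant in $\Omega$ by analyticity. This is impossible, since $w\not\equiv0$ has mean zero. \done

\begin{lemma}\label{orth}
{\bf (Identity of Rellich type)} Let $t\in\R$ and let $G$ be a union of connected components of $\{x\in\Omega:w(x)>t\}$ such that $\overline G\subset\Omega$. Let $z:=w-t$ in $G$ and $z:=0$ elsewhere. Then for all $K\in\cK$ and $\psi\in C^\infty(\Omega)$,
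\begin{align}
Q[Kw,\psi z]&=-\int z^2\,\nabla(K\log\varphi_1)\cdot\nabla\psi\,dm,\label{id1}\\
Q[z,\psi z]&=\mu t\int\psi z\,dm.\label{id2}
\end{align}
In particular,
\begin{equation}\label{id3}
Q[Kw,z]=0,\qquad Q[z]=\mu t\int z\,dm .
\end{equation}
\end{lemma}

{\em Proof:} Since $w=t$ on $\partial G$, the function $z$ is Lipschitz with compact support in $\Omega$. Moreover $\nabla z=\nabla w$ in $G$, and $\nabla z=0$ almost everywhere outside $G$. Hence, by (\ref{weq}),
$$\int\nabla z\cdot\nabla(\psi z)\,dm=\int\nabla w\cdot\nabla(\psi z)\,dm=\mu\int(z+t)\,\psi z\,dm,$$
which is (\ref{id2}).

Let $h:=K\log\varphi_1=K\varphi_1/\varphi_1$. As $K$ commutes with $\Delta$, we have $(\Delta+\lambda_1)K\varphi_1=0$. By (\ref{conj}) this means that
\begin{equation}\label{harm}
Lh=0\quad\mbox{in }\Omega .
\end{equation}
A Killing field also satisfies $K(\nabla a\cdot\nabla b)=\nabla Ka\cdot\nabla b+\nabla a\cdot\nabla Kb$ for smooth $a,b$. Applying $K$ to the equation $Lw=-\mu w$, we therefore get
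$$(L+\mu)Kw=-2\,\nabla h\cdot\nabla w .$$
We multiply by $\psi z$, integrate by parts, and use $2z\nabla w=\nabla(z^2)$:
$$Q[Kw,\psi z]=\int\psi\,\nabla h\cdot\nabla(z^2)\,dm=\int\nabla h\cdot\nabla(\psi z^2)\,dm-\int z^2\,\nabla h\cdot\nabla\psi\,dm .$$
The first integral on the right vanishes by (\ref{harm}), because $\psi z^2$ has compact support. This proves (\ref{id1}). The choice $\psi=1$ gives (\ref{id3}). \done

\begin{remark}
If $t=0$ and $\partial G$ is smooth, Green's formula gives
$$Q[Kw,z]=\int_{\partial G}(\partial_\nu u)^2\,K\cdot\nu\,dS .$$
By Hadamard's formula, the vanishing of this integral expresses that the first eigenvalue of $G$ is unchanged by rigid motions. The proof above requires no regularity of the nodal set.
\end{remark}

\subsection{The second eigenfunction}

In this subsection $k=2$, so that (\ref{spec}) gives
\begin{equation}\label{poinc}
Q[f]\ge0\qquad\mbox{for all }f\in\cH\mbox{ with }\int f\,dm=0 .
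\end{equation}
By Theorem \ref{lip} we may define $M:=\max_{\partial\Omega}w$. The two lemmas combine into the following inequality.

\begin{proposition}\label{key}
For every $t>\max\{M,0\}$,
\begin{equation}\label{keyineq}
E\int(w-t)_+\,dm\le\mu\,t\int|\nabla w|^2dm .
\end{equation}
\end{proposition}

{\em Proof:} Let $z:=(w-t)_+$ and $a:=\int z\,dm$. We may assume that $a>0$. Since $t>M$, Lemma \ref{orth} applies with $G=\{w>t\}$. For $K\in\cK$ let $p_K:=\int Kw\,dm$. The function $Kw-(p_K/a)z$ belongs to $\cH$ and has mean zero. By (\ref{poinc}) and (\ref{id3}),
$$0\le Q\Big[Kw-\frac{p_K}{a}z\Big]=Q[Kw]+\frac{\mu t}{a}\,p_K^2 .$$
Summing over $K$ and using Lemma \ref{neg}, we obtain $Ea\le\mu t\sum_Kp_K^2$. Finally $\sum_Kp_K^2\le\int|\nabla w|^2dm$ by Jensen's inequality and (\ref{frame}). \done

{\em Proof of Theorem \ref{sign}:} The Lipschitz extension is given by Theorem \ref{lip}. Suppose that $M\le0$. Then we can let $t\downarrow0$ in (\ref{keyineq}), and since $E>0$ we get $w_+\equiv0$. This is impossible, because $w\not\equiv0$ has mean zero. Hence $M>0$. The same argument applied to $-u$ gives $\min_{\partial\Omega}w<0$. \done

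{\em Proof of Theorem \ref{payne}:} Let $\Gamma_\pm$ be the set of points $\xi\in\partial\Omega$ such that $\pm u>0$ in $B\cap\Omega$ for some ball $B$ centered at $\xi$. These two sets are disjoint and relatively open. For small balls $B\cap\Omega$ is convex, hence connected, and therefore
$$\partial\Omega\setminus\cN(u)=\Gamma_+\cup\Gamma_- .$$
By Theorem \ref{sign} neither $\Gamma_+$ nor $\Gamma_-$ is empty. Since $\partial\Omega$ is connected, the set $Z:=\cN(u)\cap\partial\Omega$ is nonempty, and it disconnects $\partial\Omega$.

For $N=2$ nothing more is needed. For $N\ge3$, identify $\partial\Omega$ with $\Sp^{N-1}$ by a bi-Lipschitz map, and project stereographically from a point of $\Gamma_+$. Then $Z$ becomes a compact subset of $\R^{N-1}$, the set $\Gamma_+$ contains a neighborhood of infinity, and $\Gamma_-$ contains a ball. Every straight line through this ball meets $Z$. So the orthogonal projection of $Z$ onto a hyperplane contains an $(N-2)$-dimensional ball, and $Z$ has positive $(N-2)$-dimensional measure. \done

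\subsection{Higher eigenfunctions}

{\em Proof of Theorem \ref{higher}:} Suppose that $G_1,\dots,G_{k-1}$ are distinct interior nodal domains. Let $z_i:=w$ in $G_i$ and $z_i:=0$ elsewhere. By Lemma \ref{neg} there is $K\in\cK$ with $Q[Kw]<0$. We apply Lemma \ref{orth} with $t=0$ to $w$ or to $-w$, according to the sign of $w$ in $G_i$. Since the sets $G_i$ are disjoint, we obtain
$$Q[Kw,z_i]=0,\qquad Q[z_i,z_j]=0,\qquad1\le i,j\le k-1 .$$
Choose $(c_0,\dots,c_{k-1})\neq0$ such that $f:=c_0Kw+\sum_{i\ge1}c_iz_i$ satisfies the $k-1$ linear conditions
$$\int f\varphi_1\varphi_j\,dx=0,\qquad j=1,\dots,k-1 .$$
By (\ref{spec}) we have $0\le Q[f]=c_0^2\,Q[Kw]$. Hence $c_0=0$ and $Q[f]=0$. Consequently $f\not\equiv0$ has compact support in $\Omega$, and (\ref{spec}) shows that $\varphi_1f$ is an eigenfunction with eigenvalue $\lambda_k$. This contradicts analyticity and proves the first claim.

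Suppose now that $\cN(u)\cap\partial\Omega=\emptyset$. Each boundary point is then the center of a ball $B$ such that $B\cap\Omega$ lies in a single nodal domain. Since $\partial\Omega$ is connected, this nodal domain is the same for all boundary points. All the other nodal domains are interior, so $u$ has at most $k-1$ nodal domains. \done

\begin{remark}
The case $k=2$ gives a second proof that $\cN(u)\cap\partial\Omega\ne\emptyset$. It uses neither Proposition \ref{iu} nor Theorem \ref{lip}.
\end{remark}

\section{Quantitative estimates on the boundary}

In this section $\Omega\subset\R^N$, $k=2$ and $\|\cdot\|$ is the norm of $L^2(m)$. We assume that $\|w\|=1$, so that $\int|\nabla w|^2dm=\mu$. Recall that $M=\max_{\partial\Omega}w>0$. The first estimate of Theorem \ref{quant} comes from Proposition \ref{key}, and the second from taking linear functions $\psi$ in Lemma \ref{orth}.

\medskip
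{\em Proof of Theorem \ref{quant}:} (i) By Proposition \ref{logc}(ii), $E\ge2\pi^2D^{-2}\int|\nabla w|^2dm$. Letting $t\downarrow M$ in (\ref{keyineq}), we get
$$\int(w-M)_+\,dm\le\frac{\mu D^2}{2\pi^2}\,M .$$
Since $w$ has mean zero,
$$\frac12\int|u|\varphi_1\,dx=\int w_+\,dm\le M+\int(w-M)_+\,dm\le\Big(1+\frac{\mu D^2}{2\pi^2}\Big)M,$$
and this is (\ref{q1}).

\smallskip
(ii) If $M\ge1$, then (\ref{q2}) is obvious. Otherwise let $M<t<1$ and $z:=(w-t)_+$. We claim that
\begin{equation}\label{claim}
\|z\|^3\le(2N+4)\,\frac{\mu^2}{\lambda_1^2}.
\end{equation}
Since $(\int u_+^2dx)^{1/2}=\|w_+\|\le t+\|z\|$, estimate (\ref{q2}) will follow as $t\downarrow M$.

To prove (\ref{claim}) we may assume that $z\not\equiv0$, and choose the origin so that $\int xz\,dm=0$. We apply (\ref{id1}) with $K=\partial_i$ and $\psi=x_i$. As $-\Delta\log\varphi_1=\lambda_1+|\nabla\log\varphi_1|^2$, this gives
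\begin{equation}\label{s1}
\sum_iQ[\partial_iw,x_iz]=-\int z^2\,\Delta\log\varphi_1\,dm\ge\lambda_1\|z\|^2 .
\end{equation}
Let $p_i:=\int\partial_iw\,dm$. Because $x_iz$ has mean zero, we may replace $\partial_iw$ by $\partial_iw-p_i$ in (\ref{s1}). By Lemma \ref{neg},
\begin{equation}\label{s2}
\sum_iQ[\partial_iw-p_i]=\sum_iQ[\partial_iw]+\mu\sum_ip_i^2\le\mu^2 .
\end{equation}
Expanding the gradient and using (\ref{id2}) with $\psi=|x|^2$, we also have
\begin{equation}\label{s3}
\sum_iQ[x_iz]=N\|z\|^2+Q[z,|x|^2z]=N\|z\|^2+\mu t\int|x|^2z\,dm .
\end{equation}

It remains to bound the last integral. Let $\bar x:=\int x\,dm$ and $q:=|x-\bar x|^2$. Inequality (\ref{poinc}), applied to $x_i-\bar x_i$, gives $\int q\,dm\le N/\mu$. Applied to $q-\int q\,dm$, it gives
$$\|q\|^2\le\Big(\int q\,dm\Big)^2+\frac4\mu\int q\,dm\le\frac{(N+2)^2}{\mu^2}.$$
The origin is the barycenter of $z\,dm$, and so
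\begin{equation}\label{s4}
\int|x|^2z\,dm\le\int qz\,dm\le\frac{N+2}{\mu}\,\|z\| .
\end{equation}
By (\ref{poinc}), the Cauchy--Schwarz inequality holds for $Q$ on functions of mean zero. Hence (\ref{s1})--(\ref{s4}) yield
$$\lambda_1^2\|z\|^4\le\mu^2(N+2)\,\|z\|\,\big(\|z\|+t\big).$$
Since $\|z\|\le1$ and $t<1$, this proves (\ref{claim}) and the theorem. \done

\end{document}
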